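\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\title{A Lindemann--Weierstrass theorem for Weierstrass $\sigma$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be the Weierstrass $\sigma$-function of a lattice with algebraic invariants and complex multiplication. We show that the origin is the only algebraic point on the graph of $\sigma$. More generally, if $\alpha_1,\dots,\alpha_n$ are algebraic numbers, linearly independent over the field of multiplications, then the $3n$ numbers $\wp(\alpha_i),\zeta(\alpha_i),\sigma(\alpha_i)$ are algebraically independent. This extends the theorem of Philippon and W\"ustholz on $\wp$. The proof uses an interpolation determinant in which the archimedean, ordinary and supersingular places balance exactly.
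\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\omega_1\Z+\omega_2\Z$ be a lattice whose invariants $g_2$ and $g_3$ are algebraic. Attached to it are the three Weierstrass functions
$$\sigma(z)=z\prod_{\omega\in\Omega\setminus\{0\}}\Big(1-\frac z\omega\Big)\exp\Big(\frac z\omega+\frac{z^2}{2\omega^2}\Big),\qquad \zeta=\frac{\sigma'}{\sigma},\qquad \wp=-\zeta'.$$
The lattice has complex multiplication if $K=\Q(\omega_2/\omega_1)$ is a quadratic field. Our first result determines the algebraic points on the graph of $\sigma$ in this case.

\begin{thm}\label{graph}
Suppose $\Omega$ has algebraic invariants and complex multiplication. Then $\sigma(\alpha)$ is transcendental for every non-zero algebraic $\alpha$.
\end{thm}

We obtain this from an analogue of the Lindemann--Weierstrass theorem.

\begin{thm}\label{main}
Suppose $\Omega$ has algebraic invariants and complex multiplication. Let $\alpha_1,\dots,\alpha_n$ be algebraic numbers which are linearly independent over $K$, and let $\gamma_1,\dots,\gamma_n$ be any algebraic numbers. Then the $3n$ numbers
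$$\wp(\alpha_i),\qquad \zeta(\alpha_i),\qquad e^{\gamma_i}\sigma(\alpha_i)\qquad(1\le i\le n)$$
are algebraically independent.
\end{thm}

For example, $\wp(1),\zeta(1)$ and $\sigma(1)$ are algebraically independent when $g_2=4$ and $g_3=0$. The factors $e^{\gamma_i}$ show that, in Theorem \ref{graph}, every logarithm of $\sigma(\alpha)$ is transcendental too.

Earlier work on the graph of $\sigma$ has mostly been concerned with counting, following Masser's paper \cite{Masser} on the Riemann zeta function. Besson \cite{Besson} and Boxall and Jones \cite{BJ} bounded the number of algebraic points of degree at most $d$ and height at most $H$ lying over a disk. Boxall, Chalebgwa and Jones \cite{BCJ} obtained the bound $cd^{20}(\log d)^5(\log H)^2\log\log H$ for the whole graph, provided the period ratio in the standard fundamental domain has imaginary part at most $1.9$. For lattices with complex multiplication, Theorem \ref{graph} removes this proviso and replaces the bound by the exact count, which is $1$.

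On the side of transcendence, Schneider \cite{Schneider} showed that a non-zero algebraic $\alpha$ is not in $\Omega$ and that $\wp(\alpha)$ is transcendental. Philippon \cite{Philippon} and W\"ustholz \cite{Wustholz} proved that the $n$ numbers $\wp(\alpha_i)$ in Theorem \ref{main} are algebraically independent, and we shall use their theorem. Senthil Kumar \cite{SK}, addressing a problem mentioned by Masser, showed that $\zeta$ is transcendental at all positive rationals with at most one exception, and gave similar results for $\sigma$. The $\sigma$-conjecture of Bertolin \cite{Bertolin}, which follows from the Grothendieck--Andr\'e period conjecture, predicts that at least $3n$ of the numbers $\alpha_i,\wp(\alpha_i),\zeta(\alpha_i),\sigma(\alpha_i)$ are algebraically independent for any $\alpha_i\in\C\setminus\Omega$ which are linearly independent over the field of multiplications. Theorem \ref{main} proves this when the $\alpha_i$ are algebraic and there is complex multiplication. The recent preprint \cite{Bertolin2} concerns the values of $\wp$ together with those of $\exp$, and does not treat $\zeta$ or $\sigma$.

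The difficulty with $\sigma$ is that it has no algebraic addition theorem. The quotient $\sigma^{(t)}(\alpha)/\sigma(\alpha)$ is a polynomial of degree $t$ in $\zeta(\alpha)$, so a zero of order $T$ at $\alpha$ costs about $T^2$ algebraic conditions instead of $T$. We compensate by multiplying $\sigma(z)$ by $e^{w(z-\alpha)}$, where $w$ is a new variable. The unbounded degree then occurs only in $\zeta(\alpha)+w$. So the same number of conditions gives a zero of order $T$ for every $w$.

From these conditions we form an interpolation determinant, in the manner of Laurent \cite{Laurent}. At split primes we pay for derivatives in $z$, at inert primes we pay for derivatives in $w$, and the two costs together cancel the archimedean gain. The idea of summing $p$-adic radii over the primes goes back to the Chudnovskys \cite{CC} and Bost \cite{Bost}, and Herblot \cite{Herblot} brought densities of primes into the Schneider--Lang theorem. To show that the determinant has enough rows at the origin we combine a \L ojasiewicz inequality with a division theorem, as Brownawell \cite{Brownawell} did for the effective Nullstellensatz.

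In \S2 we describe the $p$-adic growth of $\sigma$. In \S3 we set up the auxiliary functions. We prove the \L ojasiewicz inequality in \S4 and deduce a non-vanishing result in \S5. Theorem \ref{main} is proved in \S6. In \S7 we say what the argument leaves open.

\section{Growth}

Let $p$ be a prime. We work in $\C_p$, with $|p|=1/p$, and put $r=p^{-1/(p-1)}$. We say that a formal power series is \emph{bounded by $M$} on a polydisk if each of its terms is. If a series without constant term is bounded by $r$, then its exponential is bounded by $1$.

We have
\begin{equation}\label{hurwitz}
\sigma(z)=\sum_{m\ge1}a_m\frac{z^m}{m!},
\end{equation}
where $a_m$ is a polynomial of degree at most $m$ in $g_2/4$ and $g_3/4$ with integer coefficients (see \cite{Onishi}). So, if $g_2/4$ and $g_3/4$ are $p$-adically integral, then $\sigma$ and all its derivatives are bounded by $1$ on $|z|\le r$. The radius of convergence at supersingular primes was studied by Bannai, Kobayashi and Yasuda \cite{BKY}. We need to know that there it can be brought much closer to $1$ by removing a simple factor.

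\begin{prop}\label{growth}
Let $p\ge5$ and $\rho=p^{-6/p^2}$. Suppose $g_2,g_3$ are integers of an unramified extension of $\Q_p$ and the equation $y^2=4x^3-g_2x-g_3$ has good supersingular reduction. Then there is a polynomial $\lambda(z)=\lambda_1z+\lambda_pz^p$, with $|\lambda_1|\le1$ and $|\lambda_p|\le p$, such that
$$z^2\wp(z),\qquad z^3\wp'(z)\qquad\text{and}\qquad z^{-1}\sigma(z)\exp(-z\lambda(z))$$
are bounded by $1$ on $|z|\le\rho$.
\end{prop}

\begin{proof}
We use standard facts on formal groups and division polynomials from \cite{Silverman}. Let $t=-2\wp/\wp'$. Then $t^2\wp$ and $t^3\wp'$ are integral power series in $t$, and $z=\sum b_mt^m/m$ with integral $b_m$ and $b_1=1$. The formal group has height two and the base is unramified, so the coefficients of $[p](t)$ of degree less than $p^2$ are divisible by $p$. From $z(t)=p^{-1}z([p](t))$ we see that the coefficients of $z(t)$ of degree less than $p^2$ are integral.

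Put $\rho_0=p^{-3/p^2}$. Since $m\rho_0^{m-1}\le1$ for $m\ge p^2$, the series $z(t)/t$ is bounded by $1$ on $|t|\le\rho_0$. Hence $t(z)/z$, its reciprocal, $z^2\wp$ and $z^3\wp'$ are bounded by $1$ on $|z|\le\rho_0$. Their coefficients of degree less than $p^2-1$ are integral. Write $l(z)=\log(\sigma(z)/z)=\sum_{m\ge4}l_mz^m$. As $z^2l''=1-z^2\wp$, we get
\begin{equation}\label{lm}
|m(m-1)l_m|\le1\quad(m<p^2-1),\qquad |l_m|\le m\rho_0^{-m}\quad(m\ge4).
\end{equation}

Let $\cG$ be the set of series without constant term whose exponential is bounded by $1$ on $|z|\le\rho$. This is an additive group, closed under coefficientwise limits, and so a $\Z_p$-module. For a positive integer $k$ prime to $p$ we have
$$\exp(l(kz)-k^2l(z))=\pm k^{-1}z^{k^2-1}\psi_k,$$
where the division polynomial $\psi_k$ is an integral combination of monomials in $\wp,\wp'$ with poles of order at most $k^2-1$. So $l(kz)-k^2l(z)\in\cG$. By continuity this holds for all $k\in\Z_p^\times$. Averaging $k^{-2}l(kz)-l(z)$ over the $(p-1)$th roots of unity gives
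$$l(z)\equiv\sum_{m=2+j(p-1),\ j\ge1}l_mz^m\pmod{\cG}.$$
If $3\le j\le p$ then $m<p^2-1$ and $p\nmid m(m-1)$, so $|l_m|\rho^m\le\rho^p\le r$. If $j>p$ then $m>p^2$, so $|l_m|\rho^m\le mp^{-3m/p^2}\le1/p$. Therefore $l(z)\equiv l_{p+1}z^{p+1}+l_{2p}z^{2p}$ modulo $\cG$. By \eqref{lm}, both coefficients have absolute value at most $p$.

Choose $\beta$ with $\beta^p=pl_{2p}$, so that $|\beta|\le1$. The Artin--Hasse exponential is integral, so $\sum_{j\ge0}p^{-j}(\beta z^2)^{p^j}\in\cG$. The terms with $j\ge2$ are bounded by $1/p$ on $|z|\le\rho$. Hence $\beta z^2+l_{2p}z^{2p}\in\cG$, and we take $\lambda(z)=-\beta z+l_{p+1}z^p$.
\end{proof}

\section{Auxiliary functions}

From now on $i$ runs over $1,\dots,n$. The letters $z,w,X,Y,x,q,y$ denote $n$-tuples of variables and $s$ denotes a single variable. We use multi-index notation, and $\wp(x)$ and $\zeta(x)$ are taken coordinatewise. Put $E=\C/\Omega$. Since the $\alpha_i$ are linearly independent over $K$, a theorem of Brownawell and Kubota \cite{BK} says that
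\begin{equation}\label{functional}
\text{the functions }s,\ \wp(\alpha_is),\ \zeta(\alpha_is)\text{ are algebraically independent over }\C.
\end{equation}

For $\omega\in\Omega$ we have $\zeta(z_i+\omega)=\zeta(z_i)+\eta_\omega$ and $\sigma(z_i+\omega)=\chi_\omega(z_i)\sigma(z_i)$, where $\chi_\omega(z_i)=\pm\exp(\eta_\omega(z_i+\omega/2))$. For $\ell\in\N^n$, let $\cR_\ell$ be the space of those polynomials in $w$, with coefficients entire in $z$, which are multiplied by $\chi_\omega(z_i)^{\ell_i}$ under each substitution $(z_i,w_i)\mapsto(z_i+\omega,w_i-\eta_\omega)$. Let $\Theta_\ell$ be the subspace of elements not involving $w$. The ring
$$\cA=\bigoplus_\ell\cR_\ell[s,X]\,Y^\ell$$
is stable under the derivations
$$\nabla_i=\frac{\partial}{\partial z_i}+w_iY_i\frac{\partial}{\partial Y_i},\qquad
\partial=\frac{\partial}{\partial s}+\sum_i\alpha_i\nabla_i,\qquad
\delta_i=\frac{\partial}{\partial w_i}+\frac{\partial}{\partial X_i}+\alpha_isY_i\frac{\partial}{\partial Y_i},$$
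and $\partial,\delta_1,\dots,\delta_n$ commute.

Suppose all $\ell_i\ge1$. Then $\Theta_\ell$ has dimension $\ell_1\cdots\ell_n$. It has a \emph{standard basis}, consisting of the products $f=\prod_i\sigma(z_i)^{\ell_i}\phi_i(z_i)$ in which $\phi_i$ is of the form $\wp^m$ or $\wp^m\wp'$ and has a pole of order at most $\ell_i$. Each such $f$ is a polynomial with integer coefficients in the $\sigma(z_i)$ and their derivatives. The coefficient of a maximal monomial $w^b$ in an element of $\cR_\ell$ lies in $\Theta_\ell$, and $Y^{-\ell}\nabla^b(fY^\ell)$ has the single maximal term $\ell^bw^bf$. So the elements $Y^{-\ell}\nabla^b(fY^\ell)$ form a basis of $\cR_\ell$, and
\begin{equation}\label{dim}
\dim\{R\in\cR_\ell:\deg_{w_i}R<m_i\text{ for all }i\}=\prod_i\ell_im_i.
\end{equation}

Let $\cA(L,D)$ be the space of elements of $\cA$ which involve only $\ell$ with $1\le\ell_i\le D$, have degree at most $D$ in each $X_i$, and have total degree at most $L$ in $(s,w)$. It has the basis
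\begin{equation}\label{basis}
s^aX^j\nabla^b(fY^\ell),\qquad a+|b|\le L,\quad j_i\le D,\quad 1\le\ell_i\le D,\quad f\text{ standard}.
\end{equation}
So its dimension is at least $D^{3n}L^{n+1}/(2^n(n+1)!)$.

Let $\cM$ be the field of meromorphic functions of $x$. For $P\in\cA$, define $\Phi_P\in\cM[w,q,y][[s]]$ by substituting
$$z=x+s\alpha,\qquad X=w+\zeta(x)-q,\qquad Y_i=y_i\exp(\alpha_iw_is)/\sigma(x_i).$$
This turns $\partial$ into $\partial/\partial s$ and $\delta_i$ into $\partial/\partial w_i$. Specializing further to $x=\alpha$, $q=\zeta(\alpha)$ and $y_i=e^{\gamma_i}\sigma(\alpha_i)$ gives an entire function $F_P(s,w)$. Thus $F_P$ comes from $P$ by putting
$$z=(1+s)\alpha,\qquad X=w,\qquad Y_i=\exp(\gamma_i+\alpha_iw_is).$$
Let $w_i^*=\gamma_i/\alpha_i$. At the point $(s,w)=(-1,w^*)$ we have $z=0$ and $Y_i=1$.

Until the end of \S6 we suppose that Theorem \ref{main} is false. List the $3n$ numbers, starting with the $\wp(\alpha_i)$, and consider the first one which is algebraic over the field generated by its predecessors. By \cite{Philippon,Wustholz} it is not one of the $\wp(\alpha_i)$. So there is a polynomial $Q$ in $\wp(x),q,y$, with integer coefficients, which vanishes under the above specialization. It has positive degree in one distinguished variable among $q,y$, and its leading coefficient $Q_0$ in that variable does not vanish under the specialization.

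Let $I_T$ be the set of $P\in\cA$ such that the coefficients of $1,s,\dots,s^{T-1}$ in $\Phi_P$ are divisible by $Q$ in $\cM[w,q,y,Q_0^{-1}]$. This is an ideal containing $s^T$. We have
\begin{equation}\label{ideal}
\partial I_T\subseteq I_{T-1},\qquad\delta_iI_T\subseteq I_T,\qquad s^T\text{ divides }F_P\text{ for }P\in I_T.
\end{equation}

We now write down equations for $I_T$. Let $c_1$ be the total degree of $Q$. Given a monomial in $q,y$ with partial degrees at most $D$, multiply it by $Q_0^D$ and take the remainder on division by $Q$. The result is a polynomial in $\wp(x),q,y$ with integer coefficients. Its degree is less than $c_1$ in the distinguished variable, at most $(c_1+1)D$ in each of the other $q_i,y_i$, and at most $c_1D$ in each $\wp(x_i)$. For $P\in\cA(L,D)$, replace every monomial in $q,y$ occurring in $\Phi_P$ by this remainder, and multiply by $\prod_i\sigma(x_i)^{D'}$, where $D'=(2c_1+2)D$. We obtain an expression
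$$\sum_\mu\Psi_{P,\mu}(x,s,w)\,\mu,$$
where the $\Psi_{P,\mu}$ are entire and $\mu$ runs over a set of at most $c_2D^{2n-1}$ monomials in $q,y$. Here $c_2$, and $c_3$ below, depend only on $n$ and $Q$.

\begin{lem}\label{equations}
Suppose $L+nD\le T$. An element $P\in\cA(L,D)$ lies in $I_T$ if and only if the coefficient of $x^ks^tw^h$ in $\Psi_{P,\mu}$ vanishes for all $\mu$ and all $k,t,h$ with $k_i\le D'$, $t<T$ and $|h|\le2T$. There are at most $c_3D^{3n-1}T^{n+1}$ of these conditions.
\end{lem}

\begin{proof}
We have $P\in I_T$ exactly when $s^T$ divides every $\Psi_{P,\mu}$. The substitution $(x_i,w_i)\mapsto(x_i+\omega,w_i-\eta_\omega)$ fixes the expression for $X_i$ and divides that for $Y_i$ by $\chi_\omega(x_i+\alpha_is)$. So it fixes $\Phi_P$. Hence the coefficient of $s^t$ in $\Psi_{P,\mu}$, as a function of $(x,w)$, lies in $\cR_{(D',\dots,D')}$. Its degree in $w$ is at most $t+L+nD\le2T$.

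If this coefficient is non-zero, then a maximal monomial $w^h$ in it has a non-zero coefficient in $\Theta_{(D',\dots,D')}$. In one variable such a function has $D'$ zeroes modulo $\Omega$, so it is determined by its Taylor coefficients of order at most $D'$. The corresponding statement in $n$ variables follows by taking tensor products.
\end{proof}

\section{A lower bound}

We first interpret $\cA$ geometrically. Choose functions $\vartheta_i(z_i)$, each the product of $\sigma(z_i)$ and a non-zero elliptic function. Let $U\subseteq E^n$ be the affine open set on which they are all finite and non-zero, and let $\cB$ be its coordinate ring. Put
$$\xi_i=w_i+\vartheta_i'/\vartheta_i,\qquad Z_i=\vartheta_iY_i.$$
Then $\vartheta^{-\ell}\cR_\ell\subseteq\cB[\xi]$ and $\cA\subseteq\cB[s,\xi,X,Z]$. As $\vartheta$ varies, the charts $U\times\mathbb A^{3n}$ with coordinates $\xi,X,Z$ glue to a variety $W$ of dimension $4n$ over $E^n$, and $\cA=\cO(W)[s]$. In a chart we have
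$$\partial\xi_i\in\cB,\qquad\partial X_i=0,\qquad\partial Z_i=\alpha_i\xi_iZ_i,\qquad
\delta_i=\frac{\partial}{\partial\xi_i}+\frac{\partial}{\partial X_i}+\alpha_isZ_i\frac{\partial}{\partial Z_i}.$$

Let $\Bbbk$ be an algebraic closure of $\C(s)$, and give $\Bbbk((\varpi))$ a $\varpi$-adic absolute value. The derivation $d/ds$ acts coefficientwise on this field and does not increase absolute values. By an \emph{arc} we mean a point $g\in W(\Bbbk((\varpi)))$ at which no $Z_i$ vanishes. Its image in $E^n$ has a reduction $\bar x\in E^n(\Bbbk)$. We use a chart with $\bar x\in U(\Bbbk)$ and put
$$\|g\|=\max_i\{1,|\xi_i(g)|,|X_i(g)|,|Z_i(g)|,|Z_i(g)|^{-1}\}.$$
Elements of $\cA$ can be evaluated at $g$, since $s\in\Bbbk$.

\begin{prop}\label{lower}
For each $D$ there is an integer $C$ such that, for all $L\ge C$, all non-zero $P\in\cA(L,D)$ and all arcs $g$,
$$\max\{|\partial^m\delta^jP(g)|:m\le C,\ |j|\le L\}\ge\|g\|^{-C}.$$
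\end{prop}

It is important that $C$ does not depend on $L$. The proof needs three lemmas. All tensor products are over $\C$.

\begin{lem}\label{roots}
Let $R\in\Bbbk\otimes\cR_\ell$ be non-zero. As a polynomial in $w_i$, it has no root of multiplicity greater than $\ell_i$.
\end{lem}

\begin{proof}
The existence of such a root is expressed by the vanishing of resultants. So it persists when we specialize the other variables, and the coefficients from $\Bbbk$, to complex numbers, keeping the leading coefficient non-zero. We may therefore assume that $n=1$ and $R\in\cR_\ell$.

Factorize $R$ over the field of meromorphic functions of $z$. Let $S=w^m+h(z)w^{m-1}+\cdots$ be the product of the monic irreducible factors occurring to a power greater than $\ell$, and suppose $m\ge1$. Then $S$ is invariant under $(z,w)\mapsto(z+\omega,w-\eta_\omega)$, so $h-m\zeta$ is elliptic. No elliptic function has just one simple pole modulo $\Omega$, so $h$ has a pole $z_0$. Write $R=fS^{\ell+1}S_1$ with $S_1$ monic. The leading coefficient $f\in\Theta_\ell$ has order at most $\ell$ at $z_0$. By Gauss's lemma some coefficient of $R$ has a pole at $z_0$, which is a contradiction.
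\end{proof}

\begin{lem}\label{elim}
For each integer $b\ge1$ there is an integer $b'$ with the following property. Suppose $J\ge b'$ and $1\le\ell_i\le b$, and let $R\in\Bbbk\otimes\cR_\ell$ be non-zero and of degree at most $bJ$ in each $w_i$. Then the ideal of $\Bbbk\otimes\bigoplus_\ell\cR_\ell$ generated by the $w$-derivatives of $R$ of order at most $J$ contains a non-zero element of some $\Bbbk\otimes\Theta_{\ell'}$ with $1\le\ell_i'\le b'$.
\end{lem}

\begin{proof}
Suppose $R$ is free of $w_1,\dots,w_{i-1}$. We shall find a non-zero element free of $w_1,\dots,w_i$ in the ideal generated by the derivatives of order at most $J/n$. It will satisfy the hypotheses with a larger $b$, depending only on $b$ and $n$. Doing this $n$ times proves the lemma.

Let $m=\deg_{w_i}R$ and $J_1=\lfloor J/(2n)\rfloor$. If $m\le J_1$ we differentiate $m$ times. Otherwise, by Lemma \ref{roots}, some $\C$-linear combination $R_1$ of the first $b$ derivatives of $R$ in $w_i$ is coprime to $R$, as a polynomial in $w_i$. Let $M$ be an integer. Consider $A,B\in\Bbbk\otimes\cR_{(M,\dots,M)}$ which are free of $w_1,\dots,w_{i-1}$, have degree less than $m$ in $w_i$, and have degree less than $MJ$ in each later variable. By \eqref{dim}, the pairs $(A,B)$ form a space of dimension $2mM^n(MJ)^{n-i}$, and requiring $\deg_{w_i}(AR+BR_1)<J_1$ imposes at most
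$$(2m-J_1)(M+b)^n((M+b)J)^{n-i}$$
linear conditions. As $J_1/(2m)\ge1/(8nb)$, there is a non-zero solution for some $M$ depending only on $b$ and $n$. Since $R$ and $R_1$ are coprime and $\deg_{w_i}B<m$, we have $AR+BR_1\ne0$. Differentiating this fewer than $J_1$ times removes $w_i$. We have used derivatives of order at most $J_1+b$, which is at most $J/n$ for large $J$.
\end{proof}

Let $\cD$ be the derivation of $\Bbbk\otimes\cB$ which acts as $d/ds$ on $\Bbbk$ and as $\sum_i\alpha_i\partial/\partial z_i$ on $\cB$.

\begin{lem}\label{curve}
Let $\bar x\in U(\Bbbk)$, and let $\theta\in\Bbbk\otimes\Theta_\ell$ be non-zero, with all $\ell_i\ge1$. Then $\cD^m(\vartheta^{-\ell}\theta)$ is non-zero at $\bar x$ for some $m<m_1=\prod_i2\ell_i$.
\end{lem}

\begin{proof}
Regard the finitely many elements of $\Bbbk$ involved as holomorphic functions on a small disk. Then $\theta$ becomes a function $\theta(s,z)$, and $\bar x$ lifts to a holomorphic map $z(s)$ into $\C^n$. Put $\varphi(s)=z(s)-s\alpha$. Since $\bar x$ is algebraic over $\C(s)$, it follows from \eqref{functional} that the image of $\varphi$ is Zariski dense in $E^n$. So a basis of $\Theta_{2\ell}$, which has $m_1$ elements, remains linearly independent on composition with $\varphi$. Choose a point $s_1$ at which the Wronskian of these $m_1$ functions is non-zero and $\theta(s_1,\cdot)\ne0$. Then
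$$f(z)=\theta(s_1,z+s_1\alpha)\prod_i\sigma(z_i-s_1\alpha_i)^{\ell_i}$$
is a non-zero element of $\Theta_{2\ell}$, so $f\circ\varphi$ has order less than $m_1$ at $s_1$.

If the lemma were false then $\theta(s,\varphi(s')+s\alpha)$, as a function of $(s,s')$, would be divisible by $(s-s')^{m_1}$. Putting $s=s_1$ would show that $f\circ\varphi$ has order at least $m_1$ at $s_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Put $N=(D+1)^{2n}$ and $J=\lfloor L/2\rfloor$. Let $b'$ be given by Lemma \ref{elim} with $b=4ND$, and put $m_0=(2b')^n$. We assume that $L$ is large in terms of these constants. Let $\Xi=\max_i\{1,|\xi_i(g)|\}$.

We begin by attaching an absolute value to $g$. Let $u$ be an $n$-tuple of variables. For an element of $\Bbbk((\varpi))\otimes\cB[u]$, let $\|\cdot\|$ be the largest absolute value of its coordinates in a $\C$-basis of $\cB[u]$. This is multiplicative because $\Bbbk\otimes\cB[u]$ is a domain. For $R\in\cB[s,\xi]$, let $R_g$ be the result of putting $\xi=\xi(g)+u$, and set $\|R\|=\|R_g\|$. Then $|R(g)|\le\|R\|$, and non-zero elements of $\cB[s]$ have norm $1$. Extend $\cD$ coefficientwise in $\varpi$ and $u$. It does not increase norms, and
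\begin{equation}\label{chain}
\cD R_g=(\partial R)_g+\sum_i\Big(\frac{d\xi_i(g)}{ds}-\partial\xi_i\Big)(\delta_iR)_g,\qquad\frac{\partial R_g}{\partial u_i}=(\delta_iR)_g.
\end{equation}
Hence
\begin{equation}\label{norms}
\|\delta_iR\|\le\|R\|,\qquad\|\partial R\|\le\Xi\|R\|.
\end{equation}
These inequalities extend to the fraction field of $\cB[s,\xi]$. Let $\mathfrak o$ be the valuation ring of $\|\cdot\|$ in that field and $\mathfrak m$ its maximal ideal. So $\mathfrak o$ is a discrete valuation ring or a field. Choose $\kappa$ among the $1/\xi_i$ with $\|\kappa\|=\Xi^{-1}$.

Next, let $\cN$ be the $\mathfrak o$-module generated by all $\kappa^m\partial^m\delta^jP$. By \eqref{norms}, the derivations $\kappa\partial$ and $\delta_i$ preserve $\mathfrak o$, $\mathfrak m$ and $\cN$. They do not increase the partial degrees of a polynomial in $X,Z$, or the largest norm of its coefficients. So $\cN$ is free of rank at most $N$. For $\nu=0,1,\dots$, consider the subspace of $\cN/\mathfrak m\cN$ spanned by the generators with $m+|j|\le\nu$. If two consecutive subspaces agree, they are stable under the derivations and so equal $\cN/\mathfrak m\cN$. By Nakayama's lemma, $\cN$ has a basis consisting of generators with $m+|j|\le N$.

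We claim that $\kappa^NZ^\ell\in\cN$ for some $\ell$. Choose $\ell$ such that $Z^\ell$ occurs in $P$. The operator $\delta_i-\alpha_i\ell_i's$ is locally nilpotent on $\cB[s,\xi,X]Z^{\ell'}$, and is injective on $\cB[s,\xi,X]Z^\ell$ if $\ell_i\ne\ell_i'$. Applying powers of such operators to $P$, we remove all terms except that in $Z^\ell$. We then apply the operators $\delta_i-\alpha_i\ell_is$ for as long as the result is non-zero. This gives $hZ^\ell\in\cN$, where $h\ne0$ is killed by every $\partial/\partial\xi_i+\partial/\partial X_i$. So $h$ is a polynomial in $\xi-X$ over $\cB[s]$, with partial degrees at most $D$. Applying $\kappa\partial-\kappa\sum_i\alpha_i\ell_i\xi_i$ repeatedly, we find that $\kappa^m(\partial^mh)Z^\ell\in\cN$ for all $m$.

Let $\mathcal F$ be the fraction field of $\cB[s]$, which is contained in $\mathfrak o$. The $\mathcal F$-span of the $\partial^mh$ has dimension at most $N$, so it is spanned by those with $m<N$. Take a monic element of this span with least leading monomial in $\xi-X$, for a graded monomial order. Its derivative involves only smaller monomials, so it is zero. By \eqref{functional}, the substitution $z=s\alpha$, $\xi_i-X_i=(\vartheta_i'/\vartheta_i)(\alpha_is)$ embeds the differential ring $\mathcal F[\xi-X]$ in the meromorphic functions of $s$. So our element is $1$, and the claim follows.

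We can therefore write $Z^\ell=\sum_\nu a_\nu P_\nu$, where $\|a_\nu\|\le\Xi^N$ and the $P_\nu$ are linearly independent derivatives $\partial^m\delta^jP$ with $m+|j|\le N$. Let $R$ be a non-zero maximal minor of the matrix of their coefficients as polynomials in $X,Z$. By Cramer's rule,
\begin{equation}\label{cramer}
R=Z^{-\ell}\sum_\nu A_\nu P_\nu,\qquad A_\nu=Ra_\nu\in\cB[s,\xi],\qquad\|A_\nu\|\le\Xi^N\|R\|.
\end{equation}
Moreover $R\in\vartheta^{-\ell^*}\cR_{\ell^*}[s]$ for some $\ell^*$ with $1\le\ell_i^*\le ND$, and its degree in $\xi$ is at most $N(L+N)\le bJ$.

We now show that
\begin{equation}\label{Rlarge}
|\partial^m\delta^jR(g)|\ge\Xi^{-m_0}\|R\|\quad\text{for some }m\le m_0\text{ and }|j|\le J+m_0.
\end{equation}
Suppose not. Multiply $R_g$ by a power of $\varpi$ so that it has norm $1$, and reduce modulo $\varpi$ to get a non-zero $\bar R\in\Bbbk\otimes\cB[u]$. The space $\vartheta^{-\ell^*}\cR_{\ell^*}$ is stable under translations in $\xi$. So, identifying $u$ with $\xi$, we have $\bar R\in\Bbbk\otimes\vartheta^{-\ell^*}\cR_{\ell^*}$. By \eqref{chain} and induction, $\cD^m(\partial/\partial u)^jR_g$ is a combination of the $(\partial^{m'}\delta^{j'}R)_g$ with $m'\le m$ and $|j'|\le|j|+m$, with coefficients of norm at most $\Xi^m$. Our supposition thus gives
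$$\big(\cD^m(\partial/\partial u)^j\bar R\big)(\bar x,0)=0\qquad(m\le m_0,\ |j|\le J).$$
By Lemma \ref{elim}, the ideal generated by these $(\partial/\partial u)^j\bar R$ contains a non-zero $\vartheta^{-\ell'}\theta$, with $\theta\in\Bbbk\otimes\Theta_{\ell'}$ and $1\le\ell_i'\le b'$. By Leibniz's rule, $\cD^m(\vartheta^{-\ell'}\theta)$ vanishes at $\bar x$ for all $m\le m_0$. This contradicts Lemma \ref{curve} and proves \eqref{Rlarge}.

Finally, apply the operator $\partial^m\delta^j$ from \eqref{Rlarge} to \eqref{cramer} and evaluate at $g$. Using \eqref{norms} and $J+m_0+N\le L$, we get
$$\Xi^{-m_0}\|R\|\le\|g\|^{nD}\,\Xi^{N+m_0}\|R\|\max\{|\partial^m\delta^jP(g)|:m\le m_0+N,\ |j|\le L\}.$$
As $\Xi\le\|g\|$, the proposition follows.
\end{proof}

\section{Non-vanishing}

In this section we find an element of $I_T$ of small degree which does not vanish at $(-1,w^*)$.

\begin{prop}\label{nonvanishing}
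For each $\varepsilon\in(0,1)$ there is an integer $D_1$ with the following property. For all large $T$ there exists $P\in I_T$, of total degree at most $\varepsilon T$ in $(s,w)$ and of degree at most $D_1$ in each $X_i$ and $Y_i$, such that $F_P(-1,w^*)\ne0$.
\end{prop}

We use the following division theorem of Ein and Lazarsfeld (Proposition 1.1(ii) of \cite{EL}). It is stated there over $\C$, to which $\Bbbk$ is isomorphic as a field.

\begin{thm}\label{division}
Let $V$ be a smooth projective variety of dimension $m$ over $\Bbbk$, and let $H$ and $H'$ be divisors on $V$ with $H'$ big and nef. Let $P_1,P_2,\dots$ be finitely many sections of $\cO(H)$, with non-zero base ideal $\mathfrak a$. Let $S$ be a section of $\cO(K_V+(m+1)H+H')$ whose order in every divisorial valuation is at least $m+1$ times that of $\mathfrak a$. Then $S=\sum_\nu h_\nu P_\nu$ for some sections $h_\nu$ of $\cO(K_V+mH+H')$.
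\end{thm}

\begin{proof}[Proof of Proposition \ref{nonvanishing}]
Put $L=\lfloor\varepsilon T/(13n^2)\rfloor$. Compare the dimension of $\cA(L,D)$ with the count in Lemma \ref{equations}. We see that there is a $D$, independent of $T$, such that $\cA(L,D)\cap I_{2T}$ contains a non-zero $P_0$ for all large $T$. Let $C$ be as in Proposition \ref{lower}, and let $P_\nu$ run over the $\partial^m\delta^jP_0$ with $m\le C$ and $|j|\le L$. By \eqref{ideal} these lie in $I_T$. They have degree at most $2L$ in $s$ and at most $2L$ in $w$.

Let $V$ be the smooth projective variety obtained from $W$ by letting each of $\xi_i,X_i,Z_i$ range over $\mathbb P^1$ and extending scalars to $\Bbbk$. Let $H_\xi,H_X,H_Z,H_0$ be the sums over $i$ of the divisors $\xi_i=\infty$, $X_i=\infty$, $Z_i=\infty$, $Z_i=0$ respectively. The form $\bigwedge_i(dz_i\wedge d\xi_i\wedge dX_i\wedge dZ_i/Z_i)$ is independent of the chart, so
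$$K_V=-2H_\xi-2H_X-H_Z-H_0.$$
When $n=1$, each of $H_\xi,H_X,H_Z$ is pulled back from a section of a ruled surface over $E$. These sections have self-intersection $0,0,1$, the last because the function $\sigma Y$ vanishes on $Z=0$ and on one fibre. So the three divisors are nef and $H_\xi H_XH_Z^2=1$. It follows that $H_\xi+H_X+H_Z$ is big and nef, for every $n$. We take
$$H=2LH_\xi+DH_X+DH_Z,\qquad H'=M'(H_\xi+H_X+H_Z),$$
where $M=(4n+1)C$ and $M'=4M+2$. The $P_\nu$ are sections of $\cO(H)$. Put
\begin{equation}\label{G}
G=\prod_i\sigma(z_i)^2\wp(z_i)Y_i^2\in\cO(W),
\end{equation}
and note that $F_G(-1,w^*)=1$.

We check that Theorem \ref{division} applies to $S=G^M$. A divisorial valuation can be computed along an arc $g$, transversal to the corresponding divisor at a general point. Let $h_\xi,h_X,h_Z,h_0\le1$ be the absolute values at $g$ of local equations for our four divisors, so that $h_\xi h_Xh_Zh_0\le\|g\|^{-1}$. Put $h=h_\xi^{2L}h_X^Dh_Z^D$. By Proposition \ref{lower}, some $P_\nu$ has size at least $\|g\|^{-C}h$ as a section of $\cO(H)$. On the other hand $|G(g)|\le(h_0/h_Z)^2$. So the size of $G^M$ as a section of $\cO(K_V+(4n+1)H+H')$ is at most
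$$(h_0/h_Z)^{2M}(h_\xi^2h_X^2h_Zh_0)^{-1}(h_\xi h_Xh_Z)^{M'}h^{4n+1}\le(h_\xi h_Xh_Zh_0)^Mh^{4n+1}\le(\|g\|^{-C}h)^{4n+1}.$$
Thus $G^M$ is a regular section and has the required orders.

The multipliers given by Theorem \ref{division} have no poles on $W$. So $G^M$ lies in the $\Bbbk$-span, and hence in the $\C(s)$-span, of products $AP_\nu$ with $A\in\cO(W)$. All these products, and $G^M$, lie in $\mathcal U[s]$. Here $\mathcal U\subseteq\cO(W)$ is the finite-dimensional space of elements of degree at most $(8n+2)L+M'$ in each $w_i$ and at most $D_1=(4n+1)D+M'$ in each $X_i$ and $Y_i$.

Let $\mathcal S$ be the $\C[s]$-module of elements of $\mathcal U[s]\cap I_T$ lying in the $\C(s)$-span of the products. It contains the products, and it contains $s^TG^M$. Choose a basis $S_1,S_2,\dots$ of $\mathcal S$ for which the sum of the degrees in $s$ is least. The leading coefficients are then linearly independent, so $\deg_s\sum p_jS_j=\max(\deg p_j+\deg_sS_j)$ for $p_j\in\C[s]$. The products have degree at most $2L$ and generate a submodule of full rank. So every $S_j$ has degree at most $2L$ in $s$.

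Since $F_{s^TG^M}(-1,w^*)\ne0$, some $P=S_j$ satisfies $F_P(-1,w^*)\ne0$. Its total degree in $(s,w)$ is at most $12n^2L+nM'$, which is at most $\varepsilon T$ for large $T$.
\end{proof}

\section{The determinant}

We now complete the proof of Theorem \ref{main}. Let $d$ be the degree of the number field $\mathbb F$ generated by $g_2,g_3$, the $\alpha_i$ and the $\gamma_i$. Apply Proposition \ref{nonvanishing} with $\varepsilon=1/(30d)$. Put $D=D_1+2$ and $L=\lfloor T/(12d)\rfloor$, and let $T$ be large. Implied constants are independent of $T$ and of the prime $p$ below.

We form a matrix whose columns are indexed by the basis \eqref{basis} of $\cA(L,D)$, in order of increasing $|b|$. Its rows are linear functionals on $\cA(L,D)$, of two kinds. The rows of the first kind are the coefficients in Lemma \ref{equations}, in order of increasing $t$. After them come the rows of the second kind, which are the Taylor coefficients of $F_P$ at $(-1,w^*)$ of total order at most $L$.

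Keep each row which is not a combination of earlier rows, and each column which is not a combination of earlier columns. These give a non-zero minor $\Delta$, of size $O(T^{n+1})$. We shall use the following observation several times.

\begin{lem}\label{triangular}
Over any extension field, $\Delta$ is unchanged if we add to each row of the full matrix a combination of earlier rows, and to each column a combination of earlier columns.
\end{lem}

\begin{proof}
The rows preceding a kept row are combinations of the kept rows preceding it, and likewise for columns. So the square submatrix is multiplied on each side by a unitriangular matrix.
\end{proof}

\begin{lem}\label{manyrows}
The number $N$ of kept rows of the second kind is at least $cT^{n+1}$, where $c>0$ is independent of $T$.
\end{lem}

\begin{proof}
By Lemma \ref{equations}, $N$ is the rank of the rows of the second kind on $\cA(L,D)\cap I_T$. With $P$ from Proposition \ref{nonvanishing} and $G$ from \eqref{G}, this space contains the elements $P\cdot(s+1)^a\nabla^bG$ with $a+|b|\le L/2$. The function $F_P$ is non-zero at $(-1,w^*)$, and $F_{\nabla^bG}(-1,w)$ is $2^{|b|}w^b$ plus terms of lower degree.

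Take a non-trivial combination of these elements, and let $a$ be the least exponent occurring in it. After division by $F_P$, the coefficient of $(s+1)^a$ in the corresponding function is a non-zero polynomial in $w$ of degree at most $L/2-a$. So the function has order at most $L/2$ at $(-1,w^*)$. Hence $N$ is at least the number of pairs $(a,b)$.
\end{proof}

We next describe the entries in the column $s^aX^j\nabla^b(fY^\ell)$. Let $v$ be an $n$-tuple of variables. An entry of the first kind is the coefficient of $x^ks^tw^h$ in
\begin{equation}\label{first}
s^aB(x,w)\,\frac{\partial^{|b|}\Gamma_1}{\partial v^b}\Big|_{v=0},\qquad
\Gamma_1=f(x+s\alpha+v)\exp\Big(\sum_i\ell_iw_i(\alpha_is+v_i)\Big).
\end{equation}
Here $B$ is a polynomial with integer coefficients in $w$ and the $\sigma(x_i),\sigma'(x_i),\sigma''(x_i)$. It depends on $j,\ell,\mu$ but not on $a,b$ or $T$. Put $\tilde s=s+1$ and $u=w-w^*$. An entry of the second kind is a coefficient of total degree at most $L$ in $(\tilde s,u)$ of
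\begin{equation}\label{second}
s^aw^j\,\frac{\partial^{|b|}\Gamma_2}{\partial v^b}\Big|_{v=0},\qquad
\Gamma_2=f(\tilde s\alpha+v)\exp\Big(\sum_i\ell_i\big(w_i^*(\alpha_i\tilde s+v_i)+u_i(\alpha_is+v_i)\big)\Big).
\end{equation}
All the entries are polynomials over $\Q$ in $g_2,g_3,\alpha,w^*$. In particular $\Delta\in\mathbb F$. Put
$$\Sigma_1=\sum a-\sum t,\qquad\Sigma_2=\sum|b|-\sum|h|,$$
where the sums are over the kept columns and the kept rows of the first kind. Both are $O(T^{n+2})$. We estimate $\Delta$ at every place of $\mathbb F$.

\medskip
\emph{Archimedean places.} The conjugates of $g_2,g_3$ under an embedding are the invariants of some lattice. So each conjugate of $f$ is entire and bounded by $\exp(O(1+|z|^2))$. Apply Cauchy's inequality to \eqref{first} with $|x_i|\le1$ and $|s|,|w_i|,|v_i|\le\sqrt T$, and use $b!\le T^{|b|}$. The entries of the first kind are at most $e^{O(T)}T^{(a+|b|-t-|h|)/2}$. Taking $|\tilde s|,|u_i|\le1$ in \eqref{second}, those of the second kind are at most $e^{O(T)}T^{(a+|b|)/2}$. Therefore
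\begin{equation}\label{arch}
\log|\Delta|\le\tfrac12(\Sigma_1+\Sigma_2)\log T+O(T^{n+2}).
\end{equation}

For the given embedding $\mathbb F\subseteq\C$ we can do better. Write $F_P=\sum_ts^tF_{P,t}(w)$. By \eqref{ideal}, every Taylor coefficient of $\sum_{t<T}s^tF_{P,t}(w)$ at $(-1,w^*)$ vanishes for $P\in I_T$. So it is a combination of rows of the first kind. By Lemma \ref{triangular}, we may replace $F_P$ by $\sum_{t\ge T}s^tF_{P,t}$ in the rows of the second kind. For a basis element $P$ and $|u_i|\le1$, Cauchy's inequality on $|s|=\sqrt T$ gives $|F_{P,t}|\le e^{O(T)}T^{(a+|b|-t)/2}$ for all $t$. So the new entries are at most $e^{O(T)}T^{(a+|b|-T)/2}$, and
\begin{equation}\label{gain}
\log|\Delta|\le\tfrac12(\Sigma_1+\Sigma_2-NT)\log T+O(T^{n+2}).
\end{equation}

\medskip
\emph{Exceptional primes and large primes.} Call $p$ exceptional if $p\le3$, or $p$ ramifies in $\mathbb F$ or $K$, or one of $g_2,g_3,(g_2^3-27g_3^2)^{-1},\alpha_i,w_i^*$ is not integral at some place above $p$. There are finitely many such primes. At places above them, \eqref{hurwitz} shows that every entry is at most $e^{O(T)}$. So these places contribute $O(T^{n+2})$ in total.

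If $p>2T$ is not exceptional, then all entries are integral above $p$. Indeed, by \eqref{hurwitz}, \eqref{first} and \eqref{second}, the only other denominators are factorials of integers at most $2T$. From now on $p\le2T$ is not exceptional and $|\cdot|$ is an absolute value above $p$. We write $\mathcal E_p$ for any quantity which is $O(1+T/p^2)$. With $r$ and $\rho$ as in \S2, and $0\le m\le2T$, we have
\begin{equation}\label{approx}
r^m=p^{-m/p+\mathcal E_p},\qquad|m!|\le p^{-m/p+1},\qquad\rho^{-m}=p^{\mathcal E_p}.
\end{equation}

\medskip
\emph{Primes which split in $K$.} By \eqref{hurwitz}, both $B$ and $\Gamma_1$ are bounded by $1$ for $|x_i|\le p^{-2}$, $|s|,|v_i|\le r$ and $|w_i|\le1$. So an entry of the first kind is at most
$$p^{2|k|}\,|b!|\,r^{a-t-|b|}\le p^{(t-a)/p+\mathcal E_p}.$$
Also $\Gamma_2$ is bounded by $1$ for $|\tilde s|,|u_i|,|v_i|\le r$. So an entry of the second kind is at most $r^{-2L}\le p^{(3L-a)/p+\mathcal E_p}$. Hence
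\begin{equation}\label{split}
\log|\Delta|\le(3LN-\Sigma_1)\frac{\log p}p+T^{n+1}\mathcal E_p\log p.
\end{equation}

\medskip
\emph{Primes which are inert in $K$.} By Deuring's theorem the reduction is supersingular (see Chapter 13 of \cite{Lang}). Let $\lambda$ be given by Proposition \ref{growth}. We change both the columns and the rows.

First, in \eqref{first} and \eqref{second}, multiply $\Gamma_1$ and $\Gamma_2$ by
$$\Gamma_0=\exp\Big(-\sum_i\ell_i(\alpha_is+v_i)\lambda(v_i)\Big).$$
This equals $1$ at $v=0$, and its coefficient of $v^{b'}$ is a polynomial in $s$ of degree at most $|b'|$. By Leibniz's rule, the effect is to add to each column a combination of columns \eqref{basis} with smaller $|b|$.

Second, in \eqref{first}, substitute $w_i=w_i'-\lambda(\alpha_is)$ and take the coefficient of $x^ks^tw'^h$. Since $\lambda(0)=0$, the effect is to add to each row of the first kind a combination of rows with smaller $t$. (For $t<T$, the coefficients with $|h|>2T$ vanish on $\cA(L,D)$.) By Lemma \ref{triangular}, $\Delta$ is unchanged.

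By Proposition \ref{growth} we have $f(z)=\tilde f(z)\exp(\sum_i\ell_iz_i\lambda(z_i))$, with $\tilde f$ bounded by $1$ for $|z_i|\le\rho$. Put $V_i=\alpha_is+v_i$. Then $\Gamma_0\Gamma_1=\tilde f(x+V)\exp(\sum_i\ell_i\Lambda_i)$, where
$$\Lambda_i=w_i'V_i+V_i\big(\lambda(V_i)-\lambda(\alpha_is)-\lambda(v_i)\big)+\big((x_i+V_i)\lambda(x_i+V_i)-V_i\lambda(V_i)\big).$$
Consider the polydisk
$$|x_i|\le p^{-2},\qquad|s|,|v_i|\le\rho,\qquad|w_i'|\le r.$$
The first term of $\Lambda_i$ is bounded by $r$. The second is $\lambda_pV_i(V_i^p-(\alpha_is)^p-v_i^p)$, which has integral coefficients, so it is bounded by $\rho^{p+1}\le r$. The third is divisible by $x_i$ and has coefficients of absolute value at most $p$, so it is bounded by $1/p$. Thus $\Gamma_0\Gamma_1$ is bounded by $1$, while $B$ is bounded by $p^{O(1)}$. By \eqref{approx}, a new entry of the first kind is at most
$$p^{O(1)}\,|b!|\,\rho^{-t-|b|}r^{-|h|}\le p^{(|h|-|b|)/p+\mathcal E_p}.$$
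For $|v_i|\le r$, the polynomial $\lambda(v_i)$ is bounded by $\max\{r,pr^p\}=r$. So $\Gamma_0\Gamma_2$ is bounded by $1$ for $|\tilde s|,|u_i|,|v_i|\le r$, and a new entry of the second kind is at most $r^{-2L}\le p^{(3L-|b|)/p+\mathcal E_p}$. Hence
\begin{equation}\label{inert}
\log|\Delta|\le(3LN-\Sigma_2)\frac{\log p}p+T^{n+1}\mathcal E_p\log p.
\end{equation}

\medskip
We now apply the product formula to $\Delta\ne0$, weighting each place by its local degree divided by $d$. The place in \eqref{gain} has weight at least $1/d$. The sum of $(\log p)/p$ over the split primes up to $2T$ is $\frac12\log T+O(1)$, and so is the sum over the inert primes. Also $\sum_{p\le2T}(1+T/p^2)\log p=O(T)$. When we add \eqref{arch}, \eqref{gain}, \eqref{split} and \eqref{inert}, the terms $\Sigma_1\log T$ and $\Sigma_2\log T$ therefore cancel. What remains is
$$0\le\Big(3L-\frac T{2d}\Big)N\log T+O(T^{n+2})\le-\frac{NT\log T}{4d}+O(T^{n+2}).$$
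By Lemma \ref{manyrows} this is false for large $T$. This proves Theorem \ref{main}. Theorem \ref{graph} follows on taking $n=1$ and $\gamma_1=0$. \qed

\section{When there is no complex multiplication}

Complex multiplication was needed twice: for the theorem of Philippon and W\"ustholz, and to make half of the primes supersingular. The estimate \eqref{split} holds at every non-exceptional prime for any lattice with algebraic invariants. But using it at all primes leaves a term $\frac12(\Sigma_2-\Sigma_1)\log T$ in the product formula, and we have no adequate bound for this. So we do not prove the transcendence of $\sigma(\alpha)$ for lattices without complex multiplication. Nor do we treat lattices with algebraic periods, which form the other case considered in \cite{BCJ}.

\end{document}
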